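\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\idx}{idx}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}
\begin{frontmatter}
\title{Linear differential equations on $\PP^{1}$ with many singular points and braid group orbits}
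\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study isomonodromic deformations of linear differential equations on $\PP^{1}$ of arbitrary rank. Suppose that the projective monodromy group is Zariski dense in a connected simple group and that the number of singular points exceeds a bound depending only on the rank. We show that the Zariski closure of the braid group orbit of the monodromy is a union of components of the space of all monodromies with the same local data. We also show that, in each rank, only finitely many spectral types carry algebraic solutions of the Schlesinger system with primitive and projectively infinite monodromy. The same method proves the $p$-curvature conjecture for primitive equations with sufficiently many generic singular points, and for all connections of a given rank on a generic curve of sufficiently large genus.
\end{abstract}
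\end{frontmatter}

\section*{Introduction}
The integral
\[
u(x)=\int (x-t)^{\lambda-1}\prod_{i=1}^{r}(t-a_{i})^{\mu_{i}}\,dt
\]
is the Euler transform of a solution of a first order equation. It satisfies the Jordan--Pochhammer equation, which has rank $r$ and $r+1$ singular points. The coefficients of this equation are rational in the $a_{i}$, and yet its monodromy does not change when the $a_{i}$ move.

For a general Fuchsian system
\[
\frac{du}{dx}=\sum_{i}\frac{A_{i}}{x-a_{i}}\,u,
\]
the monodromy is kept constant by solving the Schlesinger system
\[
dA_{i}=-\sum_{j\neq i}[A_{i},A_{j}]\,d\log(a_{i}-a_{j}),
\]
which contains the sixth Painlev\'e equation and the Garnier systems. Analytic continuation of its solutions is described by the action of the pure braid group on the monodromy matrices. In particular an algebraic solution gives a finite orbit. This raises two questions: which equations have finite orbits, as the Jordan--Pochhammer equation does, and what are the closures of the other orbits?

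In \cite{K}, N.~Katz shows that all irreducible rigid local systems arise from rank one by Euler transforms and additions. The works of W.~Crawley-Boevey \cite{CB}, T.~Oshima \cite{O} and K.~Hiroe \cite{H} interpret these operations as reflections in a Kac--Moody root system. Spectral types of irreducible equations become roots, and the roots which occur for given local monodromies are now known \cite{CH}. Real roots correspond to rigid equations, whose orbits are single points. An imaginary root $\mathbf{m}$ corresponds to a moduli space of dimension $2-\idx\mathbf{m}$, where $\idx$ is the index of rigidity. The root system does not describe the orbits inside this space.

On the other hand, the orbits are well understood in rank two. After the works of B.~Dubrovin and M.~Mazzocco \cite{DM}, P.~Boalch \cite{Bo} and others, O.~Lisovyy and Yu.~Tykhyy \cite{LT} classify the finite orbits for four singular points. The classification for any number of points is completed by Y.~H.~J.~Lam, A.~Landesman and D.~Litt \cite{LLL} and by S.~Bronstein and A.~Maret \cite{BM}. It shows that a finite orbit with Zariski dense monodromy in $SL_{2}$ has at most six non-scalar local monodromies. Orbit closures in rank two are studied in \cite{GT}. In arbitrary rank $r$, Landesman and Litt \cite{LL} prove by Hodge theory that a representation with finite mapping class group orbit has finite image if the genus is at least $r^{2}$. Their theorem gives no information on $\PP^{1}$, and we know of no earlier bound on the number of singular points in higher rank.

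In this paper, we answer both questions in every rank when the singular points are numerous. Our results can be summarized as follows. Let $G$ be a connected simple group of adjoint type. Let $g_{1},\ldots,g_{n}\neq 1$ generate a Zariski dense subgroup of $G$ and have product $1$. If $n$ exceeds a constant depending only on $G$, then the Zariski closure of the orbit of $(g_{1},\ldots,g_{n})$ under pure braids and conjugation is a union of irreducible components of the variety of all tuples with the same conjugacy classes and product $1$ (Theorem \ref{density}). This holds for every such tuple, with no genericity assumption on the tuple or on its eigenvalues.

Furthermore, we bound the number of singular points for finite orbits with arbitrary monodromy group (Theorem \ref{finite}). Call an irreducible local system \emph{primitive} if it is neither induced from a finite covering nor a tensor product of local systems of smaller rank. There is a constant $N(r)$ such that a primitive equation of rank $r$ with at least $N(r)$ non-scalar local monodromies deforms algebraically only if its projective monodromy group is finite (Corollary \ref{algebraic}). Examples in Section \ref{examples} show that primitivity is needed.

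Both theorems rest on the existence of a simple closed loop with monodromy of infinite order (Theorem \ref{simple}). In rank two, statements of this kind are proved in \cite{BGMW} and \cite{PSW}. Without a restriction on the rank they are false, by the work of T.~Koberda and R.~Santharoubane \cite{KS}.

As a corollary, we obtain new cases of the Grothendieck--Katz $p$-curvature conjecture. It holds for primitive equations of rank $r$ with at least $N(r)$ non-scalar local monodromies at points in generic position. It also holds for all connections of rank $r$ on a generic curve whose genus is large in terms of $r$ (Corollary \ref{pcurv}). On generic curves the conjecture was proved in rank two by A.~Patel, A.~Shankar and J.~P.~Whang \cite{PSW}.

The proofs use no Hodge theory. We first use braids to cut the tuple into many blocks, each generating a large group. This adapts the argument of Conway and Parker for finite groups (see \cite{FV}, and \cite{DT} for higher genus). Their subtuples with product $1$ are not available in an infinite group, and we replace them by a rank argument. Next we show that, if all simple loops have finite order, then the sum of the heights of the blocks is bounded by the growth of a single adelic volume. This contradicts E.~Breuillard's height gap theorem \cite{Br}. Finally we pass from Dehn twists to W.~Goldman's twist flows, an idea used for $SU(2)$ in \cite{GX}. Our constants depend on Breuillard's and are not made explicit. We do not classify the finite orbits with few singular points.

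\section{Monodromy tuples of differential equations}
\subsection{Basic notation}
Algebraic groups are taken over $\C$ and carry the Zariski topology. The identity component of $G$ is $G^{\circ}$. The fundamental group of $\PP^{1}\setminus\{a_{1},\ldots,a_{n}\}$ has standard generators $\gamma_{1},\ldots,\gamma_{n}$ with $\gamma_{1}\cdots\gamma_{n}=1$. Thus a monodromy representation is a tuple $\bg=(g_{1},\ldots,g_{n})$ with product $1$. In Sections 1 and 2 we impose no condition on the product.

For $I\subset\{1,\ldots,n\}$, let $g_{I}$ be the product of the $g_{i}$, $i\in I$, in increasing order of $i$. We call $g_{I}$ an \emph{ordered subproduct}. It is the monodromy along a simple closed loop $\gamma_{I}$. An \emph{interval} is a set of consecutive indices, or the corresponding subtuple.

\subsection{Braid transformations}
The braid group acts on tuples by the moves
\[
(\ldots,g_{i},g_{i+1},\ldots)\longmapsto(\ldots,g_{i}g_{i+1}g_{i}^{-1},g_{i},\ldots).
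\]
We write $\bg\sim\bg'$ for tuples in the same orbit, and call them \emph{equivalent}. Equivalent tuples generate the same group. The pure braid group $P_{n}$ preserves the conjugacy class of each entry. If $J$ is an interval with product $c$, then
\begin{equation}\label{moves}
(x,J)\sim(J,c^{-1}xc),\qquad (x,J)\sim(xJx^{-1},x),\qquad (J,x)\sim(cxc^{-1},J).
\end{equation}
Hence any chosen entries can be moved, without changing them or their order, so that they form an interval. The entries which they pass are replaced by conjugates.

The \emph{full twist} $\tau_{I}\in P_{n}$ of an interval $I$ conjugates the entries in $I$ by $g_{I}$ and fixes the other entries.

\subsection{Large subgroups}
\begin{df}[irreducible adjoint groups]
Let $\fg\neq0$ be a semisimple Lie algebra. A closed subgroup $G\subset\Aut(\fg)$ is an \emph{irreducible adjoint group} if $G^{\circ}=\Int(\fg)$ and $G$ acts irreducibly on $\fg$. A subset or tuple of elements of $G$ is \emph{dense} if it generates a dense subgroup of $G$. It is \emph{large} if the closure of the subgroup it generates contains $G^{\circ}$.
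\end{df}
There are finitely many such groups in each dimension, and they are defined over $\overline{\Q}$. Until the end of Section 2 we fix one, and put $d=\dim\fg$ and $e=[G:G^{\circ}]$.

An automorphism of $\fg$ commuting with $G^{\circ}$ is trivial. So a large set has trivial centralizer in $\Aut(\fg)$. It also follows that every closed normal subgroup $H\neq1$ of $G$ contains $G^{\circ}$. Indeed, otherwise $\Lie H=0$ by irreducibility, and the finite normal subgroup $H$ commutes with $G^{\circ}$.

The next lemma is a standard use of Jordan's theorem.
\begin{lem}\label{span}
There is a representation $W$ of $G$, defined over $\overline{\Q}$, with the following property. For $F\subset G$ let $\cA(F)\subset\End W$ be the unital subalgebra generated by $F$. Then $F$ is large if and only if $\cA(F)\supset\cA(G^{\circ})$, and $F$ is dense if and only if $\cA(F)=\cA(G)$.
\end{lem}
\begin{proof}
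By Jordan's theorem there is $j_{0}$ such that every finite subgroup of $GL_{d}(\C)$ has an abelian subgroup of index at most $j_{0}$. For each simple ideal $\mathfrak{s}\subset\fg$, choose an irreducible representation $W_{\mathfrak{s}}$ of the quotient $\Int(\mathfrak{s})$ of $G^{\circ}$ with $\dim W_{\mathfrak{s}}>ej_{0}$. Put
\[
W=\fg\oplus\C[G/G^{\circ}]\oplus\bigoplus_{\mathfrak{s}}\mathrm{Ind}_{G^{\circ}}^{G}W_{\mathfrak{s}}.
\]
Let $H$ be the closed subgroup generated by $F$. Then $\cA(F)$ is the linear span of $H$, so the two conditions are necessary.

Suppose that $\cA(F)\supset\cA(G^{\circ})$. Every $H$-stable subspace of $W$ is then $G^{\circ}$-stable, so $\Lie H$ is an ideal of $\fg$. If it does not contain $\mathfrak{s}$, then $H\cap G^{\circ}$ has finite image in $\Int(\mathfrak{s})$. Hence a subgroup of $H$ of index at most $ej_{0}$ has an eigenvector in $W_{\mathfrak{s}}$. The $H$-span of this vector has dimension at most $ej_{0}$. It is $G^{\circ}$-stable and therefore contains $W_{\mathfrak{s}}$, a contradiction. Thus $F$ is large. If $\cA(F)=\cA(G)$, the summand $\C[G/G^{\circ}]$ shows in addition that $H$ maps onto $G/G^{\circ}$.
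\end{proof}
Put $b=\dim\cA(G)$. A dense tuple contains a dense subtuple of length at most $b$. A tuple is dense if and only if the positive words of length less than $b$ in its entries span $\cA(G)$. In particular density is an open condition, defined over $\overline{\Q}$. The same holds for density in any group between $G^{\circ}$ and $G$.

\subsection{Decomposition into large blocks}
\begin{lem}\label{step}
There is $D=D(G)$ with the following property. Let $S=(s_{1},\ldots,s_{b})$ be dense, let $h_{1},\ldots,h_{D}\in G\setminus\{1\}$, and let $\cB\subset\End W$ be a unital subalgebra not containing $\cA(G^{\circ})$. Then
\[
(S,h_{1},\ldots,h_{D})\sim(S',h'_{1},\ldots,h'_{D})
\]
with $S'$ dense, $h'_{1}\notin\cB$ and all $h'_{i}\neq1$.
\end{lem}
\begin{proof}
Consider a tuple $(S,J)$, where $J$ has product $c$. For $1\le k\le b$ we define an operation $A_{k}$ by \eqref{moves}. Move $J$ unchanged to the left past $s_{b},\ldots,s_{k+1}$. Move it past $s_{k}$ by the second move in \eqref{moves}, which conjugates it by $s_{k}$. Then move it back, unchanged, to the right end. The new entries of $S$ are words in $S$ and $c$, and they equal the old entries when $c=1$.

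Composing these operations, we get for each positive word $w$ an equivalence
\begin{equation}\label{push}
(S,J)\sim\bigl(S_{w}(c),\,u_{w}(c)Ju_{w}(c)^{-1}\bigr),\qquad S_{w}(1)=S,\quad u_{w}(1)=w(S).
\end{equation}
Here $S_{w}(c)$ and $u_{w}(c)$ are given by words in $S$ and $c$ which depend only on $w$.

Let $h\neq1$. The span of the elements $w(S)hw(S)^{-1}$, with $w$ positive of length at most $k$, increases with $k$ inside $\cA(G)$. So for some $k<b$ it is stable under conjugation by $S$, and hence by $G$. If it lay in $\cB$, then $\cB$ would contain the closed normal subgroup generated by $h$, and hence $\cA(G^{\circ})$. Therefore, for each $0\le i<D$, there are a positive word $w_{i}$ of length less than $b$ and a linear form $\ell_{i}$ vanishing on $\cB$ with
\[
\ell_{i}\bigl(w_{i}(S)h_{i+1}w_{i}(S)^{-1}\bigr)\neq0.
\]
Choose $b$ words of length less than $b$ whose values at $S$ form a basis of $\cA(G)$. Let $\Delta(S')$ be the determinant of their values at $S'$. Put
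\[
f_{i}(c)=\Delta\bigl(S_{w_{i}}(c)\bigr)\,\ell_{i}\bigl(u_{w_{i}}(c)h_{i+1}u_{w_{i}}(c)^{-1}\bigr),\qquad c_{i}=h_{1}\cdots h_{i}.
\]
Then $f_{i}(1)\neq0$. The functions $y\mapsto f_{i}(c_{i}^{-1}y)$ are polynomials in the matrix entries of $y^{\pm1}$ on $W$, of degree bounded in terms of $G$ alone. They lie in a vector space whose dimension depends only on $G$, and we take $D$ larger than this dimension.

The matrix $\bigl(f_{i}(c_{i}^{-1}c_{j})\bigr)_{0\le i,j<D}$ is then singular. Its diagonal entries are nonzero, so it is not triangular, and $f_{i}(c_{i}^{-1}c_{j})\neq0$ for some $i<j$. The interval $J=(h_{i+1},\ldots,h_{j})$ has product $c_{i}^{-1}c_{j}$. Move it unchanged next to $S$ and apply \eqref{push} with $w=w_{i}$. The two factors of $f_{i}$ show that the new $S$ is dense and that the first entry of the new $J$ is not in $\cB$.
\end{proof}

\begin{prop}\label{blocks}
For every $m$ there is $N_{1}(G,m)$ such that each dense tuple with at least $N_{1}(G,m)$ entries different from $1$ is equivalent to a tuple containing $m$ consecutive large intervals.
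\end{prop}
\begin{proof}
Put $N_{1}=b+D+mb$. Move the entries equal to $1$ to the left end and disregard them. Bring the rest to the form $(S,R)$, with $S$ dense of length $b$.

We build an interval $B$ to the right of $R$, starting from the empty one. As long as $B$ is not large, apply Lemma \ref{step} to $S$, the first $D$ entries of $R$, and $\cB=\cA(B)$. Then move $h'_{1}$ unchanged through $R$ and add it to $B$. This keeps $S$ dense, shortens $R$ by one and increases $\dim\cA(B)$. By Lemma \ref{span}, $B$ is large after at most $b$ steps. We then leave it in place and start the next interval to its left.
\end{proof}

\section{Heights and simple closed loops}
\subsection{The height gap}
Let $L$ be a number field. For a place $v$, let $|\cdot|_{v}$ extend the standard absolute value of $\Q_{v}$, and put $n_{v}=[L_{v}:\Q_{v}]/[L:\Q]$. Then $\sum_{v\mid\infty}n_{v}=1$, and $\sum_{v}n_{v}\log|x|_{v}=0$ for $x\in L^{\times}$. For a finite set $F\subset GL_{q}(L)$ define
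\[
R_{v}(F)=\lim_{k\to\infty}\max_{f\in F^{k}}\|f\|_{v}^{1/k},\qquad
\hat{h}(F)=\sum_{v}n_{v}\log\max\{1,R_{v}(F)\}.
\]
The limit does not depend on the choice of the operator norm $\|\cdot\|_{v}$.
\begin{thm}[Breuillard \cite{Br}]\label{gap}
There is $\varepsilon(q)>0$, independent of $L$, such that $\hat{h}(F)>\varepsilon(q)$ whenever $F$ generates a group which is not virtually solvable.
\end{thm}

\subsection{Growth of volumes}
\begin{lem}\label{convex}
For $\eta>0$ and $k\ge1$ there is $C\ge1$ with the following property. Let $K\subset K'\subset\mathbb{R}^{k}$ be symmetric convex bodies, and let $\lambda$ be the least number with $K'\subset\lambda K$. Then
\[
\log\lambda\le\eta+\frac{C}{2}\log\frac{\vol K'}{\vol K}.
\]
\end{lem}
\begin{proof}
Choose $z\in K'$ and a linear form $\ell$ with $|\ell|\le1$ on $K$ and $\ell(z)=\lambda$. For $0\le t<(\lambda-1)/(\lambda+1)$, the set $(1-t)z+tK$ lies in $K'$ and is disjoint from $K$. Also the linear map $x\mapsto\frac12(x+\ell(x)z)$ sends $K$ into $K'$ and has determinant $2^{-k}(1+\lambda)$. Hence
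\[
\frac{\vol K'}{\vol K}\ge\max\left\{1+\Bigl(\frac{\lambda-1}{\lambda+1}\Bigr)^{k},\ 2^{-k}\lambda\right\}.
\]
If $\log\lambda>\eta$, the first bound keeps the logarithm of the ratio above a positive constant. The second bound then gives the assertion.
\end{proof}

\begin{prop}\label{volume}
There is a constant $m(q,d)$ with the following property. Let $L$ be a number field, and let $F_{1},\ldots,F_{m}\subset GL_{q}(L)$ be finite sets containing $1$, none of which generates a virtually solvable group. Let $X$ and $Y$ be finite spanning sets of row vectors and of column vectors over $L$. Suppose that
\[
x f_{1}\cdots f_{m}\,y
\]
is a sum of $d$ roots of unity for all $x\in X$, $f_{j}\in F_{j}$ and $y\in Y$. Then $m<m(q,d)$.
\end{prop}
\begin{proof}
After a change of basis, $Y$ contains the standard basis. Put $X_{j}=XF_{1}\cdots F_{j}$, so that $X=X_{0}\subset\cdots\subset X_{m}$. The coordinates of the vectors in $X_{m}$ are algebraic integers, all of whose conjugates have absolute value at most $d$.

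For a finite place $v$, let $K_{j,v}\subset L_{v}^{q}$ be the lattice spanned by $X_{j}$. Let $V_{j,v}$ be the maximum of $|\det(x_{1},\ldots,x_{q})|_{v}$ over $x_{i}\in X_{j}$. For an infinite place $v$, let $K_{j,v}\subset\C^{q}$ be the absolutely convex hull of $X_{j}$, and put $V_{j,v}=(\vol K_{j,v})^{1/2}$. In both cases $K_{j,v}$ is the unit ball of a norm.

Let $\lambda_{j,v}\ge1$ be the maximum over $X_{j}$ of the norm with unit ball $K_{j-1,v}$. Every element of $F_{j}$ maps $K_{j-1,v}$ into $K_{j,v}$, so its operator norm for this norm is at most $\lambda_{j,v}$. Therefore
\[
R_{v}(F_{j})\le\lambda_{j,v}.
\]
At a finite place we have $\lambda_{j,v}\le V_{j,v}/V_{j-1,v}$. To see this, take a basis of $K_{j-1,v}$ in $X_{j-1}$ and replace a suitable member by a vector of $X_{j}$ of norm $\lambda_{j,v}$. At the infinite places we apply Lemma \ref{convex} with $k=2q$ and $\eta=\varepsilon(q)/2$. Summing over $v$ and $j$, we obtain
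\begin{equation}\label{telescope}
\sum_{j=1}^{m}\hat{h}(F_{j})\le\frac{m\,\varepsilon(q)}{2}+C\sum_{v}n_{v}\log\frac{V_{m,v}}{V_{0,v}}.
\end{equation}

Let $\delta\in L^{\times}$ be the determinant of a basis contained in $X$. At finite places, $V_{m,v}\le1$ and $V_{0,v}\ge|\delta|_{v}$. At infinite places, $K_{m,v}$ lies in the polydisc of radius $d$, and $K_{0,v}$ contains the absolutely convex hull of this basis. Hence $V_{m,v}/V_{0,v}\le C'|\delta|_{v}^{-1}$ there, with $C'=C'(q,d)$. By the product formula, the last sum in \eqref{telescope} is at most $\log C'$. Theorem \ref{gap} now gives $m\,\varepsilon(q)/2<C\log C'$.
\end{proof}

\subsection{Simple closed loops of infinite order}
\begin{prop}\label{infinite}
There is $m_{0}=m_{0}(G)$ with the following property. Every tuple formed by $m_{0}$ consecutive large intervals is equivalent to a tuple $\bg$ having an interval $I$ such that
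\begin{enumerate}
\item the entries in $I$ form a large set, and so do the entries outside $I$,
\item $g_{I}$ has an eigenvalue on $\fg$ which is not a root of unity.
\end{enumerate}
\end{prop}
\begin{proof}
Put
\[
m=\max_{q\le d^{2}}m(q,d),\qquad M=(2d^{2}+1)(m+1),\qquad m_{0}=e+M+1.
\]
Among the first $e$ intervals there is a nonempty run of consecutive ones whose total product $u$ lies in $G^{\circ}$. For $1\le j\le M$, let $F_{j}$ consist of $1$ and the entries of the $j$-th interval after this run.

Take $f_{j}\in F_{j}$, and move the chosen entries next to the run. This gives an interval with product $uf_{1}\cdots f_{M}$. It contains the run and leaves the last large interval untouched, so it satisfies condition 1. It remains to refute the assumption that all eigenvalues of all these products are roots of unity.

We may suppose that all entries are defined over a number field $L$. Indeed, consider the tuples whose entries lie in the same components of $G$ as the given ones, whose intervals are dense in the same groups, and for which the products $uf_{1}\cdots f_{M}$ have the same characteristic polynomials. They form a nonempty variety over $\overline{\Q}$, which has a $\overline{\Q}$-point.

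In $\End(\fg_{L})$ consider the subspaces
\[
U_{j}=\mathrm{span}(uF_{1}\cdots F_{j}),\qquad U'_{j}=\mathrm{span}(F_{j+1}\cdots F_{M})\qquad(0\le j\le M).
\]
The first sequence increases and the second decreases, so together they change at most $2d^{2}$ times. Hence there is $k$ such that $U_{j}=U$ and $U'_{j}=U'$ are constant for $k\le j\le k+m$. For $k<j\le k+m$ we then have $UF_{j}\subset U$ and $F_{j}U'\subset U'$. Thus $F_{j}$ acts by right multiplication on
\[
Q=U/\{x\in U\mid\tr(xU')=0\}.
\]
The closed group generated by $F_{j}$ acts on $Q\otimes\C$ and contains $G^{\circ}$. We have $u\in U$ and $1\in U'$, and the function $h\mapsto\tr(uh)$ is not constant on $G^{\circ}$, because $u\in G^{\circ}$. So the semisimple group $G^{\circ}$ acts nontrivially on $Q\otimes\C$. Therefore the group generated by $F_{j}$ in $GL(Q)$ is not virtually solvable.

Let $X\subset Q$ be the image of $uF_{1}\cdots F_{k}$. Let $Y\subset Q^{*}$ be the image of $F_{k+m+1}\cdots F_{M}$ under the trace pairing. Both are spanning sets. The numbers in Proposition \ref{volume} for $F_{k+1},\ldots,F_{k+m}$ are the traces $\tr(uf_{1}\cdots f_{M})$, and these are sums of $d$ roots of unity. This contradicts the choice of $m$.
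\end{proof}

Propositions \ref{blocks} and \ref{infinite} give the following.
\begin{thm}\label{simple}
For every irreducible adjoint group $G$ there is $N_{2}(G)$ such that each dense tuple with at least $N_{2}(G)$ entries different from $1$ is equivalent to a tuple having an interval $I$ with properties 1 and 2 of Proposition \ref{infinite}.
\end{thm}

\section{Braid group orbits and isomonodromic deformations}
\subsection{Orbit closures}
In this subsection $G$ is connected, simple and of adjoint type, so that large means dense. For conjugacy classes $C_{1},\ldots,C_{n}$ put
\[
\mathcal{X}=\{\bh\in C_{1}\times\cdots\times C_{n}\mid h_{1}\cdots h_{n}=1\}.
\]
The group $P_{n}\times G$ acts on $\mathcal{X}$, where $G$ acts by conjugation.

Let us recall the local structure of $\mathcal{X}$ at a dense tuple $\bh$ (see \cite{Go} and \cite{GHJW}). The variety $\mathcal{X}$ is smooth at $\bh$, of dimension $\sum_{i}\dim C_{i}-d$. Its tangent space consists of the cocycles $\zeta$ of the fundamental group with values in $\fg$ which are coboundaries on each $\langle\gamma_{i}\rangle$. The corresponding first order deformation is
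\begin{equation}\label{deform}
\tilde{h}(\gamma)=\bigl(1+\epsilon\ad\zeta(\gamma)\bigr)h(\gamma)\in\End(\fg)[\epsilon],\qquad\epsilon^{2}=0.
\end{equation}
Poincar\'e duality and the Killing form $\kappa$ give a nondegenerate pairing $\omega$ on the quotient of the tangent space by the coboundaries.

For $K\subset\{1,\ldots,n\}$ and $t\in G$ commuting with $h_{K}$, the \emph{twist} of $\bh$ along $K$ by $t$ is defined as follows. Gather the entries in $K$ into an interval by a braid, conjugate them by $t$, and apply the inverse braid. For $w\in\fg$ fixed by $h_{K}$, the twists by $\exp(sw)$ define a tangent vector $\xi_{K,w}$. It is Poincar\'e dual to the cycle $\gamma_{K}\otimes w$, that is,
\begin{equation}\label{goldman}
\omega(\xi_{K,w},\zeta)=\pm\kappa\bigl(w,\zeta(\gamma_{K})\bigr).
\end{equation}
The twist by $h_{K}$ itself is the action of a pure braid. Hence a closed $P_{n}$-stable set containing $\bh$ contains the twists of $\bh$ along $K$ by all elements of the closure of $\langle h_{K}\rangle$.

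\begin{lem}\label{dominant}
Let $\bg$ contain $d(d^{2}+1)$ disjoint dense intervals $I_{j}$ whose products have infinite order. Let $T_{j}\neq1$ be the identity component of the closure of $\langle g_{I_{j}}\rangle$. For $t\in\prod_{j}T_{j}$, let $\bg(t)$ be obtained by conjugating each $I_{j}$ by $t_{j}$. Then there is $K\subset\bigcup_{j}I_{j}$ such that the map $t\mapsto g(t)_{K}\in G$ is dominant.
\end{lem}
\begin{proof}
First we note that the ordered subproducts of the entries of $d^{2}$ disjoint dense intervals span $\End(\fg)$. Indeed, their span cannot increase with each of the $d^{2}$ intervals. So at some stage it is stable under right multiplication by a dense interval. It contains $1$, and a dense interval generates $\End(\fg)$ by Burnside's theorem.

Divide the intervals, in their order, into $d$ groups of $d^{2}+1$. In the $\nu$-th group, let $\mathfrak{t}_{\nu}$ be the Lie algebra of the group $T_{j}$ belonging to the last interval. Since this interval is dense, it has an entry $x_{\nu}$ with $(1-\Ad x_{\nu})\mathfrak{t}_{\nu}\neq0$. Let $p_{\nu}$ be an ordered subproduct of the entries of the other $d^{2}$ intervals, and let $K$ be the set of all chosen indices.

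We vary only the parameters $t_{\nu}$ of the last intervals. The resulting map is $\prod_{\nu}p_{\nu}t_{\nu}x_{\nu}t_{\nu}^{-1}$. Its differential at the identity, after right translation, has image
\[
\sum_{\nu=1}^{d}\Ad(p_{1}x_{1}\cdots p_{\nu-1}x_{\nu-1})\,\Ad(p_{\nu})\,(1-\Ad x_{\nu})\mathfrak{t}_{\nu}.
\]
The possible operators $\Ad(p_{\nu})$ span $\End(\fg)$. So we can choose the $p_{\nu}$ successively in such a way that each summand enlarges the sum of the preceding ones, until that sum is $\fg$.
\end{proof}

\begin{lem}\label{cocycle}
Let $\bh\in\mathcal{X}$, and let $R$ be an interval which is a disjoint union of $2d^{2}$ dense intervals. Let $\zeta$ be a cocycle, with deformation $\tilde{h}$ as in \eqref{deform}. Write $\tr'$ for the coefficient of $\epsilon$ in the trace. Suppose that there is a unit $\tilde{u}\in\End(\fg)[\epsilon]$ with
\[
\tr'(\tilde{u}\,\tilde{h}_{K})=0\qquad\text{for all }K\subset R.
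\]
Then there is $v\in\fg$ with $\zeta(\gamma_{i})=(1-\Ad h_{i})v$ for all $i\in R$.
\end{lem}
\begin{proof}
Put $E=\End(\fg)$. Let $U_{j}\subset E[\epsilon]$ be the $\C$-span of the $\tilde{h}_{K}$ with $K$ contained in the first $j$ intervals, so that $U_{0}=\C$. Since $\dim E[\epsilon]=2d^{2}$, we have $U_{j}=U_{j-1}$ for some $j$. Then $U_{j}$ is stable under right multiplication by the $\C$-algebra $\cB$ generated by the $\tilde{h}_{i}$ in the $j$-th interval. Consequently
\begin{equation}\label{vanish}
\tr'(\tilde{u}\,xAy)=0\qquad(x\in U_{j},\ A\in\cB),
\end{equation}
where $y$ is $1$ or any $\tilde{h}_{i}$ from a later interval.

The algebra $\cB$ maps onto $E$. The kernel is a sub-bimodule of $\epsilon E$, so it is $0$ or $\epsilon E$. In the second case $\cB=E[\epsilon]$, and \eqref{vanish} fails for $x=y=1$ and $A=\epsilon\tilde{u}^{-1}$. Hence $\cB$ is the graph of a derivation of $E$, which is inner. After conjugating everything by an element of $1+\epsilon E$, we have $\cB=E$.

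Now \eqref{vanish} and the cyclicity of the trace show that $y\tilde{u}x\in E$. Taking $x=y=1$ gives $\tilde{u}\in E$. It follows that $\tilde{h}_{i}\in E$ for all $i\in R$. Thus the cocycle $\ad\zeta$ with values in $E$ agrees with a coboundary on these generators. We conclude by applying a $G$-equivariant projection $E\to\ad\fg$.
\end{proof}

\begin{thm}\label{density}
Let $G$ be a connected simple group of adjoint type. There is $N_{3}(G)$ with the following property. Suppose that $n\ge N_{3}(G)$ and that $C_{i}\neq\{1\}$ for all $i$. Then for every dense tuple $\bg\in\mathcal{X}$, the Zariski closure $Z$ of the $(P_{n}\times G)$-orbit of $\bg$ is a union of irreducible components of $\mathcal{X}$.
\end{thm}
\begin{proof}
We may replace $\bg$ by an equivalent tuple and permute the $C_{i}$ accordingly. Put $k=2d(d^{2}+1)+2d^{2}$ and $N_{3}=N_{1}(G,km_{0})$. We apply Proposition \ref{blocks}, and then Proposition \ref{infinite} to each run of $m_{0}$ large intervals. So we may assume that $\bg$ contains $k$ disjoint dense intervals $I_{j}$ whose products have infinite order.

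Divide $\{1,\ldots,n\}$ into three consecutive intervals $R_{-},R_{0},R_{+}$, containing respectively $d(d^{2}+1)$, $2d^{2}$ and $d(d^{2}+1)$ of the $I_{j}$. Define $\bg(t)$ as in Lemma \ref{dominant}, using all the $I_{j}$. The full twists $\tau_{I_{j}}$ show that this irreducible family lies in $Z$. Let $Z'$ be an irreducible component of $Z$ containing it. Then $Z'$ is stable under $G$ and contains $\bg$.

Lemma \ref{dominant} gives subsets $K_{\pm}\subset R_{\pm}$. Consider the finitely many sets
\begin{equation}\label{sets}
K=K_{-}\cup K'\quad(K'\subset R_{0}\cup R_{+}),\qquad K=K'\cup K_{+}\quad(K'\subset R_{-}\cup R_{0}).
\end{equation}
For each of them the map $Z'\to G$, $\bh\mapsto h_{K}$, is dominant. This is seen by varying only the parameters $t_{j}$ belonging to $R_{-}$, respectively to $R_{+}$.

Outside a countable union of proper closed subsets, an element of $G$ generates a dense subgroup of a maximal torus. We can therefore choose a smooth point $\bh\in Z'$ of $Z$ such that all the $I_{j}$ are dense for $\bh$, and $h_{K}$ has this property for all $K$ in \eqref{sets}. For these $K$, the vectors fixed by $h_{K}$ form the Lie algebra of the closure of $\langle h_{K}\rangle$. Hence all the $\xi_{K,w}$ are tangent to $Z$ at $\bh$. So are the coboundaries.

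Let $\zeta\in T_{\bh}\mathcal{X}$ be orthogonal to $T_{\bh}Z$ for $\omega$. For $K$ in \eqref{sets}, define $w\in\fg$ by
\[
\kappa(w,x)=\tr\bigl((\ad x)\,h_{K}\bigr)\qquad(x\in\fg).
\]
Then $w$ is fixed by $h_{K}$, and \eqref{goldman} gives
\[
\tr'(\tilde{h}_{K})=\kappa\bigl(w,\zeta(\gamma_{K})\bigr)=0.
\]
We apply Lemma \ref{cocycle} to $R_{0}\cup R_{+}$ with $\tilde{u}=\tilde{h}_{K_{-}}$, and to $R_{-}\cup R_{0}$ with $\tilde{u}=\tilde{h}_{K_{+}}$. The difference of the two vectors $v$ obtained is fixed by the dense interval $R_{0}$, so they are equal. Thus $\zeta$ is a coboundary.

Since $\omega$ is nondegenerate, $T_{\bh}Z=T_{\bh}\mathcal{X}$. Hence $Z'$ is an irreducible component of $\mathcal{X}$. Its finitely many translates under $P_{n}$ are components too. Their union is closed and contains the orbit, so it equals $Z$.
\end{proof}

For an irreducible tuple in $GL_{r}(\C)$ with product $1$ and conjugacy classes $C_{i}$, the index of rigidity is $\idx=2r^{2}-\sum_{i}\dim C_{i}$.
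\begin{cor}
Consider an equation of rank $r\ge2$ whose monodromy group has closure containing $SL_{r}$. Suppose that it has at least $N_{3}(PGL_{r})$ singular points, all with non-scalar local monodromy. Then the closure of its braid group orbit in the moduli space of irreducible representations with the same local monodromies has the full dimension $2-\idx$.
\end{cor}
\begin{proof}
The projection to tuples in $PGL_{r}$ is equivariant, and it has finite fibres once the $C_{i}$ are fixed. By Theorem \ref{density} the dimension is therefore $\sum_{i}\dim C_{i}-2(r^{2}-1)$.
\end{proof}

\subsection{Algebraic isomonodromic deformations}
\begin{df}[adjoint quotients]
Let $\mathbf{G}\subset GL_{r}(\C)$ be a closed subgroup. Let $\fg$ be a minimal nonzero $\mathbf{G}$-stable ideal of the quotient of $\Lie\mathbf{G}$ by its radical. The image of $\mathbf{G}$ in $\Aut(\fg)$ is an irreducible adjoint group, which we call an \emph{adjoint quotient} of $\mathbf{G}$.
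\end{df}
There are at most $r^{2}$ adjoint quotients, and there is at least one unless $\mathbf{G}^{\circ}$ is solvable. Put
\[
N(r)=r^{2}\max\{N_{2}(G)\mid\dim G\le r^{2}\}\qquad(r\ge2).
\]

\begin{thm}\label{finite}
Let $\bg$ be a tuple in $GL_{r}(\C)$ whose $P_{n}$-orbit is finite modulo conjugation. Let $\mathbf{G}$ be the closure of the group it generates. Then, in every adjoint quotient $G$ of $\mathbf{G}$, fewer than $N_{2}(G)$ of the $g_{i}$ have nontrivial image.
\end{thm}
\begin{proof}
Suppose not. After a braid, the image of $\bg$ in $G\subset\Aut(\fg)$ has an interval $I$ as in Theorem \ref{simple}. By finiteness, $\tau_{I}^{k}\bg=z\bg z^{-1}$ for some $k\ge1$ and $z\in GL_{r}(\C)$. The element $z$ normalizes $\mathbf{G}$. Replacing $k$ by a multiple and $z$ by the corresponding power, we may assume that $z$ preserves $\fg$.

The automorphism of $\fg$ induced by $z$ commutes with the entries outside $I$, so it is trivial. Then the image of $g_{I}^{k}$ commutes with the entries in $I$, so it is trivial as well. This contradicts property 2 of $I$.
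\end{proof}

\begin{lem}\label{primitive}
Consider a primitive local system of rank $r$ on a punctured $\PP^{1}$, with infinite projective monodromy and at least $N(r)$ non-scalar local monodromies. Then the closure $\mathbf{G}$ of its monodromy group has an adjoint quotient $G$ in which at least $N_{2}(G)$ local monodromies are nontrivial.
\end{lem}
\begin{proof}
We use Clifford theory. The representation is not induced, so it is isotypic for $\mathbf{G}^{\circ}$. It is therefore a tensor product $V_{1}\otimes V_{2}$ of projective representations, where $\mathbf{G}^{\circ}$ is irreducible on $V_{1}$ and $V_{2}$ has finite image. The fundamental group is free, so both factors lift to linear representations. By primitivity one of them has dimension one. This is $V_{2}$, because the projective monodromy is infinite.

Thus the derived algebra of $\Lie\mathbf{G}$ is semisimple and acts irreducibly. By Schur's lemma, a non-scalar element of $\mathbf{G}$ acts nontrivially on it. Such an element is therefore nontrivial in one of the at most $r^{2}$ adjoint quotients.
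\end{proof}

Let us say that an equation \emph{deforms algebraically} if its monodromy is that of a fibre of an algebraic flat connection on
\[
\{(x,s)\in\PP^{1}\times B\mid x\neq a_{1}(s),\ldots,a_{n}(s)\},
\]
where $B$ is a connected variety, \'etale over the configuration space of $n$ points of $\PP^{1}$. Irregular singular points are allowed. An algebraic solution of the Schlesinger system gives such a connection. The image of $\pi_{1}(B)$ has finite index in the fundamental group of the configuration space, and it fixes the conjugacy class of the monodromy. Hence the braid group orbit is finite modulo conjugation (see also \cite{Co}). Theorem \ref{finite} and Lemma \ref{primitive} give the following.

\begin{cor}\label{algebraic}
Suppose that an equation of rank $r$ deforms algebraically and that its monodromy is primitive and projectively infinite. Then it has fewer than $N(r)$ singular points with non-scalar local monodromy. In particular, if points with scalar local monodromy are omitted, only finitely many spectral types of rank $r$ carry algebraic solutions of the Schlesinger system with such monodromy.
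\end{cor}

\subsection{Examples: the limits of the bounds}\label{examples}
\noindent(1) Rigid equations.

A non-scalar conjugacy class in $GL_{r}$ has dimension at least $2r-2$. So $\idx=2$ forces $n\le r+1$. The Jordan--Pochhammer equation attains this bound, and for generic exponents its monodromy is dense in $GL_{r}$. Its orbit is a single point. Hence the constant in Corollary \ref{algebraic} must grow at least linearly with $r$.

\medskip
\noindent(2) Tensor products.

Let $V_{1}$ be a hypergeometric local system of rank two whose monodromy is dense in $SL_{2}$. Let $V_{2}$ be an irreducible local system of rank two with finite monodromy and with arbitrarily many non-scalar local monodromies. Then $V_{1}\otimes V_{2}$ is irreducible of rank four, it is projectively infinite, and its orbit is finite. In agreement with Theorem \ref{finite}, its adjoint quotient sees only three singular points.

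\medskip
\noindent(3) Induced equations.

The direct image of a local system of rank one under the map $x\mapsto x^{2}$ has a finite orbit, whatever the number of its singular points. It is in general irreducible and projectively infinite. Here $\mathbf{G}^{\circ}$ is a torus, and there is no adjoint quotient.

\subsection{Vanishing of $p$-curvatures}
We first extend Theorem \ref{simple} to higher genus.
\begin{thm}\label{genus}
There is $N'(r)$ with the following property. Let $U$ be a smooth complex algebraic curve of genus at least $N'(r)$, with any number of punctures. Let $\rho\colon\pi_{1}(U)\to GL_{r}(\C)$ have an image which is not virtually solvable. Then $\rho$ has infinite order on some simple closed loop.
\end{thm}
\begin{proof}
We replace $\rho$ by its composition with an adjoint quotient $G$ of the closure of its image. View $U$ as a sphere with handles and punctures, joined to a base point by disjoint arcs. Some set of at most $b$ standard generators has dense image. A neighbourhood of the corresponding handles, punctures and arcs is a subsurface $S$ with one boundary circle, such that $\rho(\pi_{1}(S))$ is dense. Only finitely many topological types of $S$ occur, and all but at most $b$ handles lie outside $S$.

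Suppose first that $\rho$ is trivial on one of these handles, with standard loops $\alpha$ and $\beta$. Slide one foot of the handle along any $w\in\pi_{1}(S)$. This diffeomorphism sends $\beta$ to a simple loop which equals $\beta w$ modulo the normal closure of $\alpha$. Hence every element of $\rho(\pi_{1}(S))$ is the image of a simple loop. This group is finitely generated, linear and infinite, so by Schur's theorem it contains an element of infinite order.

Otherwise, cut each handle outside $S$ along a standard loop with nontrivial image. This produces as many boundary circles with nontrivial monodromy as we need, provided that the genus is large. We take these monodromies as the entries $h_{i}$, and the images of the standard generators of $\pi_{1}(S)$ as the dense tuple.

The proof of Lemma \ref{step} uses the dense tuple only through \eqref{push}. In the present case \eqref{push} is obtained by pushing the disc which contains the boundary circles of $J$ along the loop $w$ in $S$. The result is given by words depending only on $w$ and the type of $S$. When $c=1$ the disc can be filled in, so the images of the generators of $\pi_{1}(S)$ are unchanged and $J$ is conjugated by $\rho(w)$.

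Thus the proof of Proposition \ref{blocks} gives $m_{0}$ consecutive large intervals of boundary circles, lying in a planar subsurface. Proposition \ref{infinite} gives a simple loop of infinite order there, and it is a simple loop of $U$.
\end{proof}

The Grothendieck--Katz conjecture asserts that an algebraic connection whose $p$-curvatures vanish for almost all primes $p$ has finite monodromy. A punctured complex curve is called \emph{generic} if it lies over the generic point of the moduli space of pointed curves over $\Q$. For $\PP^{1}$ this means that, when three punctures are normalized to $0,1,\infty$, the others are algebraically independent over $\Q$. We use two known results on connections whose $p$-curvatures vanish for almost all $p$.
\begin{enumerate}
\item On a generic curve, the monodromy along every simple closed loop has finite order (Shankar \cite{Sh}).
\item If the monodromy group is virtually solvable, then it is finite (D.~and G.~Chudnovsky, Andr\'e and Bost; see \cite{An} and \cite{Bos}).
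\end{enumerate}

\begin{cor}\label{pcurv}
Consider a connection of rank $r\ge2$ on a generic punctured curve, whose $p$-curvatures vanish for almost all $p$. Its monodromy group is finite in each of the following cases.
\begin{itemize}
\item[{\em (i)}] The curve has genus zero, the monodromy is primitive, and at least $N(r)$ local monodromies are non-scalar.
\item[{\em (ii)}] The curve has genus at least $N'(r)$.
\end{itemize}
\end{cor}
\begin{proof}
By the first result above, all simple closed loops have monodromy of finite order. In case (i), Lemma \ref{primitive} and Theorem \ref{simple} show that the projective monodromy group is finite. In case (ii), Theorem \ref{genus} shows that the monodromy group is virtually solvable. In both cases the second result applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} Y.~Andr\'e, Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork, in: Geometric aspects of Dwork theory, de Gruyter, 2004.
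\bibitem{BGMW} I.~Biswas, S.~Gupta, M.~Mj, J.~P.~Whang, Surface group representations in $SL_{2}(\C)$ with finite mapping class orbits, Geom. Topol. 26 (2022).
\bibitem{Bo} P.~Boalch, From Klein to Painlev\'e via Fourier, Laplace and Jimbo, Proc. London Math. Soc. 90 (2005).
\bibitem{Bos} J.-B.~Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES 93 (2001).
\bibitem{Br} E.~Breuillard, A height gap theorem for finite subsets of $GL_{d}(\overline{\Q})$ and nonamenable subgroups, Ann. of Math. 174 (2011).
\bibitem{BM} S.~Bronstein, A.~Maret, Tykhyy's conjecture on finite mapping class group orbits, arXiv:2409.04379.
\bibitem{Co} G.~Cousin, Algebraic isomonodromic deformations of logarithmic connections on the Riemann sphere and finite braid group orbits on character varieties, Math. Ann. 367 (2017).
\bibitem{CB} W.~Crawley-Boevey, On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero, Duke Math. J. 118 (2003).
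\bibitem{CH} W.~Crawley-Boevey, A.~Hubery, The Deligne--Simpson problem, arXiv:2509.11998.
\bibitem{DM} B.~Dubrovin, M.~Mazzocco, Monodromy of certain Painlev\'e-VI transcendents and reflection groups, Invent. Math. 141 (2000).
\bibitem{DT} N.~Dunfield, W.~Thurston, Finite covers of random 3-manifolds, Invent. Math. 166 (2006).
\bibitem{FV} M.~Fried, H.~V\"olklein, The inverse Galois problem and rational points on moduli spaces, Math. Ann. 290 (1991).
\bibitem{Go} W.~Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, Invent. Math. 85 (1986).
\bibitem{GX} W.~Goldman, E.~Xia, Ergodicity of mapping class group actions on $SU(2)$-character varieties, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.
\bibitem{GHJW} K.~Guruprasad, J.~Huebschmann, L.~Jeffrey, A.~Weinstein, Group systems, groupoids, and moduli spaces of parabolic bundles, Duke Math. J. 89 (1997).
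\bibitem{H} K.~Hiroe, Linear differential equations on $\PP^{1}$ and root systems, J. Algebra 382 (2013).
\bibitem{K} N.~Katz, Rigid local systems, Ann. of Math. Stud. 139, Princeton Univ. Press, 1996.
\bibitem{KS} T.~Koberda, R.~Santharoubane, Quotients of surface groups and homology of finite covers via quantum representations, Invent. Math. 206 (2016).
\bibitem{LLL} Y.~H.~J.~Lam, A.~Landesman, D.~Litt, Finite braid group orbits on $SL_{2}$-character varieties, arXiv:2308.01376.
\bibitem{LL} A.~Landesman, D.~Litt, Canonical representations of surface groups, Ann. of Math. 199 (2024).
\bibitem{LT} O.~Lisovyy, Yu.~Tykhyy, Algebraic solutions of the sixth Painlev\'e equation, J. Geom. Phys. 85 (2014).
\bibitem{O} T.~Oshima, Fractional calculus of Weyl algebra and Fuchsian differential equations, MSJ Memoirs 28, 2012.
\bibitem{PSW} A.~Patel, A.~Shankar, J.~P.~Whang, The rank two $p$-curvature conjecture on generic curves, Adv. Math. 386 (2021).
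\bibitem{GT} A.~Salehi Golsefidy, N.~Tamam, Closure of orbits of the pure mapping class groups in the character variety, Proc. Natl. Acad. Sci. USA 122 (2025).
\bibitem{Sh} A.~Shankar, The $p$-curvature conjecture and monodromy around simple closed loops, Duke Math. J. 167 (2018).
\end{thebibliography}
\end{document}
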